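\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{exam}[theo]{Example}
\newtheorem{rema}[theo]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\g}{\mathfrak g}
\newcommand{\ft}{\mathfrak t}
\newcommand{\A}{\mathcal A}
\newcommand{\Hit}{\mathcal H}
\newcommand{\bM}{\mathbf M}
\newcommand{\bN}{\mathbf N}
\newcommand{\Sp}{\mathsf{Sp}}
\newcommand{\SO}{\mathsf{SO}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\jet}{jet}
\DeclareMathOperator{\Gr}{Gr}

\title[Homotopy types of Langlands dual Hitchin fibres]{Langlands duality for the homotopy types of singular Hitchin fibres}
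\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compare singular fibres of the $\Sp(2n,\C)$- and $\SO(2n+1,\C)$-Hitchin systems, with no restriction on the singularities of the spectral curve. If this curve is irreducible and reduced and the symplectic determinant has a zero of odd order, then the symplectic fibre and each half of the orthogonal fibre have the same $\ell$-adic homotopy type for every odd prime $\ell$. In particular, their $\Z_\ell$-cohomology rings are isomorphic. We show that they need not be homotopy equivalent.

After dividing by an explicit finite group, the comparison holds for all elliptic fibres of all simple groups that are not simply laced, away from the prime $2$ (or $3$ for $\mathsf G_2$). The proof models a Hitchin fibre by a stack of Stokes data defined over $\Z$ and applies the exceptional isogeny to its reduction at that prime.
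\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a compact Riemann surface of genus at least $2$ and $G$ a complex simple group. The Hitchin map
\[ \Hit_G:\mathcal M_G\to B_G \]
fibres the moduli space of $G$-Higgs bundles on $X$ over a vector space, and the components of its general fibre are torsors under an abelian variety \cite{Hi87}. Passing to the Langlands dual group $G^L$ preserves the base and dualises this abelian variety. Hitchin proved this for the pair $\Sp(2n,\C)$, $\SO(2n+1,\C)$ and for $\mathsf G_2$ \cite{Hi07}, and Donagi and Pantev proved it in general \cite{DP12}. The relation between the singular fibres is much less understood.

For the symplectic and odd orthogonal groups, a point $b=(a_2,\dots,a_{2n})$ of the base defines the spectral curve
\[ \Sigma:\quad \eta^{2n}+a_2\eta^{2n-2}+\dots+a_{2n}=0, \]
with the involution $\eta\mapsto-\eta$. Horn \cite{Ho20} compared the two fibres when $\Sigma$ is irreducible and reduced and has a smooth quotient by this involution. For these fibres of $\mathfrak{sl}(2)$-type he found that the abelian parts of the spectral data are dual, while the non-abelian parts are isomorphic. His proof is a reduction to rank one, where the two groups are isogenous. Such a reduction is not available for worse singularities.

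The general comparison of cohomology known so far is additive. In his proof of the non-standard fundamental lemma, Ng\^o identifies the stable parts of the cohomology of dual elliptic fibres as graded vector spaces in characteristic zero \cite[\S 8.8]{Ng10}; see also \cite{GWZ20}. This does not compare cup products or torsion. In this paper we compare the homotopy types.

\subsection*{Langlands duality for singular fibres}
We write $Y\simeq_\ell Y'$ if two spaces have the same $\ell$-adic homotopy type, that is, equivalent pro-$\ell$ completions \cite{AM69,Mo96}. The orthogonal fibre is the disjoint union of two halves $\Hit^{-1}_{\SO(2n+1,\C)}(b)^{\epsilon}$, indexed by the second Stiefel--Whitney class $\epsilon\in\Z/2$. We assume $n\geq2$ throughout.

\begin{theo}[Theorem \ref{theo:classical}]\label{intro:1}
Let $\Sigma$ be irreducible and reduced, with arbitrary singularities, and let $a_{2n}$ have a zero of odd order. Then
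\[ \Hit^{-1}_{\Sp(2n,\C)}(b)\ \simeq_\ell\ \Hit^{-1}_{\SO(2n+1,\C)}(b)^{\epsilon} \]
for every odd prime $\ell$ and both values of $\epsilon$.
\end{theo}

Hence these two projective varieties have isomorphic cohomology groups over $\Z[\frac12]$, isomorphic cohomology rings over $\Z_\ell$, and the same Steenrod operations at odd primes. The isomorphism of non-abelian parts found by Horn does not persist in general, even up to homotopy.

\begin{theo}[Theorem \ref{theo:two}]\label{intro:2}
Let $n\ge3$ and let $X$ have genus at least $4$. There is a point $b$ as in Theorem \ref{intro:1} with
\[ \pi_3\big(\Hit^{-1}_{\Sp(2n,\C)}(b)\big)=\Z/2,\qquad \pi_3\big(\Hit^{-1}_{\SO(2n+1,\C)}(b)^\epsilon\big)=0. \]
\end{theo}

Theorem \ref{intro:1} is a case of a statement about all elliptic fibres. If $G$ is simply laced, then $G$ and $G^L$ have the same Lie algebra, so we consider the other types. Put $p=2$ for $\mathsf B_n,\mathsf C_n,\mathsf F_4$ and $p=3$ for $\mathsf G_2$.

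\begin{theo}[Theorem \ref{theo:duality}]\label{intro:3}
Let $b\in B_G$ be elliptic and let $b^L\in B_{G^L}$ be the corresponding point. There are explicit finite abelian $p$-groups $\Gamma$, $\Gamma^L$, acting by twists of the abelian spectral data, such that the orbifold quotients satisfy
\[ \Hit_G^{-1}(b)/\Gamma\ \simeq_\ell\ \Hit_{G^L}^{-1}(b^L)/\Gamma^L \qquad\text{for all primes }\ell\ne p. \]
\end{theo}

\subsection*{Stokes data and the exceptional isogeny}
In characteristic $p$ there is a bijective isogeny $G\to G^L$. Friedlander \cite{Fr75} combined it with \'etale homotopy theory to compare the classifying spaces of the two groups away from $p$, and we use his idea. It cannot be applied to Higgs bundles directly, since the differential of the isogeny kills some of the root spaces. We therefore first replace the Hitchin fibre by a homotopy equivalent stack defined by equations in the group $G$.

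This stack is built from Stokes data (see \cite{Bo14}) attached to the zeros of the discriminant. Its local factors are braid varieties. A relation between such varieties and affine Springer fibres was proposed by Shende, Treumann and Zaslow \cite{STZ17} and by Trinh \cite{Tr21}, and studied for homogeneous elements by Bezrukavnikov, Boixeda Alvarez, McBreen and Yun \cite{BBMY22}. We need it for all singularities and compatibly with gluing. We prove it in this form by factorising loops and by the WKB method.

\subsection*{Reader's guide}
Section \ref{sec:cut} decomposes a Hitchin fibre, up to homotopy, into an abelian piece and local pieces. Section \ref{sec:stokes} describes the local pieces by Stokes data. In Section \ref{sec:duality} we reduce the resulting model modulo $p$ and prove Theorems \ref{intro:1} and \ref{intro:3}. Section \ref{sec:two} contains the proof of Theorem \ref{intro:2}.

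\section{Cutting a Hitchin fibre into local pieces}\label{sec:cut}

\subsection{Elliptic Hitchin fibres}
Let $G$ be a connected complex semisimple group with maximal torus $T$, normaliser $N$, Weyl group $W$ and cocharacter lattice $\Lambda$. Write $\chi:\g\to\ft/W$ for the characteristic polynomial map. Embed $G$ into a special linear group so that it is stable under Hermitian adjoints and $T$ is diagonal. Let $K$ be the subgroup of unitary elements and $T_c=T\cap K$. Norms of matrices are operator norms.

Our arguments apply to Higgs fields twisted by any line bundle $M$ of positive degree, in particular by $K_X$. Fix a point $b$ of the Hitchin base whose discriminant is not identically zero. Let $x_1,\dots,x_m$ be the zeros of the discriminant. Away from them the eigenvalues $\{\lambda\in\ft\otimes M\mid\chi(\lambda)=b\}$ form a principal $W$-bundle, the cameral cover. Let $W_b\subset W$ be its monodromy group.

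The point $b$ is \emph{elliptic} if $\ft^{W_b}=0$. In this case a Higgs bundle over $b$ has no invariant reduction to a proper parabolic subgroup, so it is stable. Its automorphism group embeds into the finite group $T^{W_b}$.

\subsection{Gluing}
We denote the Borel construction of an $H$-space $Y$ by $Y_{hH}$. For a compact subsurface $\Omega\subset X$ and a smooth $G$-bundle $E$ on it, let $\mathcal C(\Omega,E)$ be the space of pairs $(\bar\partial_E,\Phi)$ with $\bar\partial_E\Phi=0$ and $\chi(\Phi)=b$. All objects are smooth up to the boundary, and we use the $C^\infty$-topology. Put
\[ \bM_G(\Omega)=\bM(\Omega)=\bigsqcup_E\mathcal C(\Omega,E)_{h\operatorname{Aut}(E)}, \]
where $E$ runs over the topological types. For elliptic $b$, the space $\bM(X)$ is the homotopy type of the Hitchin fibre regarded as an orbifold. By the slice theorem, the map $\bM(X)\to\Hit_G^{-1}(b)$ is locally on the target equivalent to a map $Y_{hH}\to Y/H$ with $H\subset T^{W_b}$.

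Let $\Omega$ be a compact submanifold of $X$ avoiding the $x_i$. Define $\bN(\Omega)$ in the same way, using smooth fields $\Phi$ with $\chi(\Phi)=b$ and no holomorphic structure. The frames in which $\Phi$ lies in $\ft\otimes M$ form an $N$-bundle. Thus $\bN(\Omega)$ classifies the $N$-bundles on $\Omega$ that lift the cameral cover.

\begin{lemm}\label{lemm:glue}
Let $\Omega$ be a compact subsurface and $D$ a union of disjoint closed discs in its interior. Assume that every $x_i\in\Omega$ is an interior point of $D$, and put $\Omega^\circ=\overline{\Omega\setminus D}$. Then $\bM(\Omega)$ is the homotopy pullback of
\[ \bM(D)\longrightarrow\bN(\partial D)\longleftarrow\bN(\Omega^\circ). \]
\end{lemm}

\begin{proof}
Fix $E$. Let $\mathcal C'$ be the space of smooth fields $\Phi$ on $\Omega$ with $\chi(\Phi)=b$, together with a holomorphic structure on $E|_D$ making $\Phi|_D$ holomorphic. Away from the $x_i$, the adjoint bundle is the direct sum of the image and the kernel of $\ad\Phi$. The equation $\bar\partial_E\Phi=0$ determines the first component of $\bar\partial_E$ and leaves the second free. So the gauge equivariant map $\mathcal C(\Omega,E)\to\mathcal C'$ has affine fibres, and a continuous extension operator for smooth functions gives it a section. It is therefore a homotopy equivalence.

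Near $\Omega^\circ$ the field $\Phi$ is an arbitrary section of a fibre bundle. Hence the restriction $\mathcal C'\to\mathcal C(D,E)$ is a Serre fibration. Its fibre is weakly equivalent to the space of extensions of $\Phi|_{\partial D}$ to $\Omega^\circ$. The classifying space of smooth $G$-bundles on $\Omega$ is likewise the homotopy pullback of those on $D$ and $\Omega^\circ$ over that on $\partial D$. The two statements together give the claim.
\end{proof}

\subsection{Higgs fields on a disc}
Choose a coordinate $z$ centred at one of the $x_i$ and trivialise $M$ near this point. Let $D_r=\{|z|\le r\}$ be a disc containing no other zero of the discriminant, and let
\[ \A_r=\{\Phi:D_r\to\g\text{ holomorphic}\mid\chi(\Phi)=b\}. \]
Holomorphic $G$-bundles on a closed disc are trivial, locally in continuous families \cite{Do92}. The group of holomorphic maps $D_r\to G$ retracts onto $K$. Thus $\bM(D_r)\simeq(\A_r)_{hK}$. Lemma \ref{lemm:glue}, applied to two concentric discs, shows that the restrictions $\A_r\to\A_{r'}$ are weak equivalences.

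Let $d$ be the order of the discriminant at $z=0$, and fix an integer $\nu>d|W|$. Write $\jet$ for reduction modulo $z^\nu$, and consider the affine variety
\[ J=\{\Phi\in\g[z]/z^\nu\mid\chi(\Phi)\equiv b \bmod z^\nu\}. \]

\begin{lemm}\label{lemm:jet}
The map $\jet:\A_r\to J$ is a weak equivalence.
\end{lemm}

\begin{proof}
Let $\tilde\A_r$ be the space of holomorphic maps $D_r\to\g$ with jet in $J$. It is the product of $J$ and a vector space. Let $\chi_i$ be the components of $\chi$, and $H$ the Gram matrix of their gradients for the Killing form. Then $\Delta=\det H$ is a non-zero multiple of the discriminant. For a vector $v$ put
\[ \Phi_v=\Phi+\Delta(\Phi)\sum_i\big(\operatorname{adj}H(\Phi)\,v\big)_i\nabla\chi_i(\Phi). \]
Taylor's formula gives $\chi(\Phi_v)=\chi(\Phi)+\Delta(\Phi)^2\big(v+Q(\Phi,v)\big)$, where $Q$ is a polynomial of order at least two in $v$.

Let $\Phi\in\tilde\A_r$ and $t\in[0,1]$. Since $\nu>2d$, the right-hand side of
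\begin{equation}\label{eq:newton}
v+Q(\Phi,v)=t\,\big(b-\chi(\Phi)\big)/\Delta(\Phi)^2
\end{equation}
is holomorphic near $z=0$ and vanishes there. So \eqref{eq:newton} has a unique small solution on a smaller disc. After shrinking $r$, this deforms any compact family in $\tilde\A_r$ into $\A_r$, and it fixes the members already in $\A_r$. Restriction to smaller discs is a weak equivalence for both spaces. Hence so is $\A_r\subset\tilde\A_r$.
\end{proof}

\section{Stokes data for singular Higgs fields}\label{sec:stokes}

\subsection{The Stokes varieties}\label{ssec:varieties}
We keep the local notation. Write $z=e^\zeta$ with $\zeta=s+i\theta$, and denote $\partial/\partial\zeta$ by a prime. Choose a holomorphic $\lambda(\zeta)\in\ft$ with $\chi(\lambda)=b$. Then $\lambda(\zeta+2\pi i)=w^{-1}\lambda(\zeta)$ for some $w\in W$, which we lift to $\dot w\in N\cap K$. Put
\[ S=\int_0^z\lambda\,dz. \]
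For each root $\alpha$, the Puiseux series $\alpha(S)$ has a leading term $c_\alpha e^{m_\alpha\zeta}$ with $c_\alpha\ne0$ and $m_\alpha\ge1$.

Choose increasing angles $\theta_j$, $j\in\Z$, with $\theta_{j+k}=\theta_j+2\pi$. We require the intervals $I_j=[\theta_{j-1},\theta_j]$ to have length at most $1$, and:
\begin{itemize}
\item[a)] $\re(c_\alpha e^{im_\alpha\theta_j})\ne0$ for all $\alpha$ and $j$;
\item[b)] for each $j$ there is $v_j\in i+[-1,1]$ with $\re(v_jc_\alpha e^{im_\alpha\theta})\neq0$ for all $\alpha$ and all $\theta\in I_j$.
\end{itemize}
By compactness, any sufficiently fine generic subdivision will do. Shrink the disc and rescale $z$ by a positive constant. We may then work on $D=D_1$ and assume that no $\re\alpha(S)$ vanishes for $|\theta-\theta_j|\le\delta$, where $\delta>0$ is small. Let $B_j=TU_j$ be the Borel subgroup whose roots satisfy $\re\alpha(S)>0$ on the ray $\theta=\theta_j$, with unipotent radical $U_j$. Define
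\begin{align*}
V&=\{(u_1,\dots,u_k)\in U_1\times\dots\times U_k\mid u_1\cdots u_k\in\dot wT\},\\
\hat Y&=\{(g_j)_{j\in\Z}\mid g_j^{-1}g_{j+1}\in B_j,\ g_{j+k}=g_j\dot w\}\subset G^k.
\end{align*}
The torus $T$ acts on $V$ by conjugation, and $G\times T^k$ acts on $\hat Y$ from the left and right. Setting $g_{j+1}=g_ju_j$ for $1\le j<k$ gives $G\times^TV\cong\hat Y/T^k$.

Let $w_j\in W$ be the relative position of $(B_{j-1},B_j)$. Let $\mathcal F$ be the variety of cyclic sequences of Borel subgroups $(y_j)_{j\in\Z/k}$ with $(y_{j-1},y_j)$ in position $w_j$. The map
\[ \hat Y\to\mathcal F,\qquad y_j=g_jB_jg_j^{-1}, \]
is a torsor under $\prod_j(B_{j-1}\cap B_j)$. So $G\times^TV\to\mathcal F$ is a Zariski locally trivial bundle of affine spaces. Using the Chevalley group scheme, this bundle is defined over $\Z$.

The compactification in the next lemma is a family of brick varieties \cite{Es16}.

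\begin{lemm}\label{lemm:brick}
Over $\Z$, the scheme $\mathcal F$ is the complement of a relative normal crossing divisor in a smooth projective scheme over $G/T$.
\end{lemm}

\begin{proof}
A path in the regular part of $\ft$, whose end points have regular real parts, defines an element of the braid group of $W$. Suppose that the roots cross the imaginary axis only transversally and anticlockwise. Then a small perturbation exhibits this element as a positive word. The word is reduced if each root crosses at most once.

By b) we have $m_\alpha|I_j|<\pi$. So on a small circle the path $S$, for $\theta_0\le\theta\le\theta_k$, represents $\beta=\tilde w_1\cdots\tilde w_k$, where the tilde denotes the positive lift. The path $e^{-i(\theta-\theta_0)}S$ represents $\tilde w_\circ^{-2}\beta$, where $w_\circ$ is the longest element. This braid is again positive. Indeed, the roots with $m_\alpha>1$ still turn anticlockwise. Those with $m_\alpha=1$ are almost constant and avoid the imaginary axis by a).

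The positive braid monoid embeds into the braid group \cite{De72}. Hence $\beta=\tilde w_\circ\tilde s_1\cdots\tilde s_l$ in the monoid, for some simple reflections $s_i$. The Bruhat decomposition shows that $\mathcal F$ depends, up to isomorphism, only on the element $\beta$ of the monoid. So it is the scheme of sequences $(y_0,\dots,y_l)$ with $(y_{i-1},y_i)$ in position $s_i$ and $y_l$ opposite to $y_0$.

Now allow $y_{i-1}=y_i$ as well. This gives an open subscheme of an iterated $\mathbb P^1$-bundle over the flag scheme, in which these equations define a normal crossing divisor. It is projective over the scheme $G/T$ of opposite pairs $(y_0,y_l)$. All its strata are smooth over $\Z$ and map $G$-equivariantly to $G/T$. They are therefore smooth over $G/T$.
\end{proof}

In particular $\hat Y$ is smooth. In the rest of this section we work with the manifold $Y=\hat Y/T_c^k$. Its maps to $G\times^TV$ and $\mathcal F$ are bundles with contractible fibres.

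We will use a real parameter $R\to\infty$. A matrix depending on $R$ is \emph{subexponential} if its norm is at most $e^{o(R)}$. The inverse of a subexponential element of $G$ is subexponential. A point of $Y$ is subexponential if $g_1,\dots,g_k$ are. For families, all hypotheses and estimates are understood to be uniform.

\subsection{From Stokes data to Higgs fields}
Let $g\in Y$, and write $g_j^{-1}g_{j+1}=u_jt_j$ with $u_j\in U_j$ and $t_j\in T$. Define a smooth path $g(\theta)$ in $G/T_c$ as follows. It equals $g_j$ on $[\theta_{j-1}+\delta,\theta_j-\delta]$, and
\[ g(\theta)=g_j\exp\big(\psi(\theta-\theta_j)\log u_j\big)\,|t_j|^{\psi(\theta-\theta_j)}\qquad\text{for }|\theta-\theta_j|\le\delta. \]
Here $|t_j|$ is the positive part of $t_j$, and $\psi$ is a fixed smooth function equal to $0$ near $-\delta$ and to $1$ near $\delta$. Put
\[ \sigma=g(\theta)e^{RS}. \]
Then $\sigma K$ is a single-valued map from the punctured disc to $G/K$.

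Fix $0<r\le1$. We use the factorisation of a smooth loop in $G$ into a holomorphic and a unitary loop \cite[Chapter 8]{PS86}. It gives a unique holomorphic $F:D_r\to G$ with $FK=\sigma K$ on $\partial D_r$ and $F(0)$ positive Hermitian. Define
\[ \Phi_{R,r}(g)=R^{-1}F^{-1}\partial_zF . \]
This is $K$-equivariant and continuous in $(g,R,r)$.

\begin{prop}\label{prop:RH}
Let $g$ be subexponential and put $h=\sigma^{-1}F$. Then $F(0)$ is subexponential, and so is $h$ on compact subsets of $D_r\setminus\{0\}$. On $\partial D_r$ we have $h\in K$ and
\[ \Phi_{R,r}(g)=\Ad(h^{-1})\lambda+o(1). \]
Hence $\Phi_{R,r}(g)$ is bounded on $D_r$, and its characteristic polynomial converges uniformly to $b$. These estimates are locally uniform in $r$.
\end{prop}

\begin{proof}
By scaling we may take $r=1$. For local lifts of $g(\theta)$ as above,
\[ \sigma^{-1}d\sigma=R\,dS+\vartheta,\qquad\vartheta=\Ad(e^{-RS})(g^{-1}dg). \]
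The form $\vartheta$ is supported in the sectors $|\theta-\theta_j|\le\delta$. On compact subsets of $D\setminus\{0\}$, its $\ft$-component is $o(R)$ and its root components are exponentially small, by the definition of $B_j$. The same holds for their derivatives.

Give the trivial bundle the metric $|v|_\sigma=|\sigma^{-1}v|$. In the unitary frame $\sigma$ its Chern connection is $\vartheta^{0,1}-(\vartheta^{0,1})^*$. Since $\ft$ is abelian, the curvature is $o(R)$ on compact sets. Now $\log\|h\|=\sup_{|v|=1}\log|Fv|_\sigma$, and each $Fv$ is a holomorphic section. So the Laplacian of $\log\|h\|$ is at least $-o(R)$.

Let $\mu(s)$ be the maximum of $\log\|h\|$ on $|z|=e^s$, and fix $s_0<-1$. It follows that $\mu(s)+\varepsilon Rs^2$ is convex on $[s_0,0]$ for some $\varepsilon=o(1)$. Moreover $\mu(0)=0$. The function $\log\|F\|$ is subharmonic on $D$ and differs from $\log\|h\|$ by at most $CR|z|+o(R)$. Therefore
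\[ \mu(s_0+1)-\mu(s_0)\ge-CRe^{s_0}-o(R), \]
with $C$ independent of $s_0$. By convexity, $\mu(s)\le(CRe^{s_0}+o(R))|s|$ on $[s_0+1,0]$. As $s_0$ is arbitrary, we obtain
\begin{equation}\label{eq:slope}
0\le\log\|h\|\le o(R)\,|s|
\end{equation}
locally uniformly for $s\le 0$. This proves the claim on $h$. The claim on $F(0)$ follows from the maximum principle on small circles.

Divide \eqref{eq:slope} by $|s|$ and let $s\to0$. The Hermitian part of $\partial_sh\,h^{-1}$ is then at least $-o(R)$ on $\partial D$. It is traceless, so it is $o(R)$. Since $F$ and $S$ are holomorphic,
\[ \partial_sh\,h^{-1}+i\,\partial_\theta h\,h^{-1}=-2\vartheta(\partial_{\bar\zeta})=o(R). \]
The second summand is Hermitian on $\partial D$, because $h$ is unitary there. So both summands are $o(R)$. The assertion now follows from
\[ h'h^{-1}=Rz\big(\Ad(h)\Phi_{R,1}(g)-\lambda\big)-\vartheta(\partial_\zeta) \]
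and the maximum principle.
\end{proof}

\subsection{From Higgs fields to Stokes data}
We start with a criterion for a group element to be close to $B_j$.

\begin{lemm}\label{lemm:contract}
Let $c>0$, and let $\xi\in\ft$ satisfy $\re\alpha(\xi)\ge c$ for the roots of $B_j$. Suppose that $q\in G$ and $e^{-R\xi}qe^{R\xi}$ are subexponential. Then $q\in\kappa B_j$ for some $\kappa\in K$ with $\|\kappa-1\|\le e^{-cR+o(R)}$. Here $\xi$ may depend on $R$.
\end{lemm}

\begin{proof}
Let $v$ be a unit highest weight vector for $B_j$, of regular weight. Its orbit embeds $G/B_j$ into a projective space. The bound on $e^{-R\xi}qe^{R\xi}$ shows that the lower weight components of $qv$ are at most $e^{-cR+o(R)}$. The bound on $q$ gives $|qv|\ge e^{-o(R)}$. So $qB_j$ is within $e^{-cR+o(R)}$ of the base point of $G/B_j=K/T_c$.
\end{proof}

The next proof uses the classical WKB method of integration along monotone paths \cite{Fe93}.

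\begin{prop}\label{prop:WKB}
For each large $R$, let $\Phi_R$ be a continuous family of holomorphic maps $D\to\g$ parametrised by a compact space $C$. Assume that $\Phi_R$ is uniformly bounded and that $\jet\chi(\Phi_R)\to\jet b$. Let $F$ solve $\partial_zF=RF\Phi_R$ with $F(0)=1$.

Then there are $r_1>0$ and, for large $R$, continuous subexponential maps $g:C\to Y$ with the following property. For $|z|=r_1$ and $\theta\in I_j$, the matrix
\[ F^{-1}g_je^{RS} \]
is subexponential over each subset of $C$ on which $\chi(\Phi_R)\to b$ uniformly, and it is bounded if $\chi(\Phi_R)=b$.
\end{prop}

\begin{proof}
\emph{Eigenvalues.} We have $\chi(\Phi_R)-b=O(|z|^\nu)+o(1)$. On bounded sets, a $W$-orbit in $\ft$ depends on its image in $\ft/W$ H\"older continuously with exponent $1/|W|$. Also $|\alpha(\lambda)|\ge c|z|^d$ for some $c>0$, and $\nu>d|W|$.

So we can fix a small $r>0$ with the following property. For any $0<\rho<r/2$ and large $R$, the field $\Phi_R$ has a holomorphic eigenvalue $\tilde\lambda\in\ft$ near $\lambda$ for $\rho/e\le|z|\le er$, and the ratios
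\[ \alpha(z\tilde\lambda)\big/m_\alpha c_\alpha e^{m_\alpha\zeta} \]
are so close to $1$ that a) and b) hold for $\alpha(z\tilde\lambda)$, with the same signs and a uniform margin. Let $\tilde S_j$ be the primitive of $\tilde\lambda\,dz$ that equals $S$ at $\log\rho+i\theta_j$. Then $\tilde S_j=O(|z|)$ and $\tilde S_{j+1}-\tilde S_j=O(\rho)$, with constants independent of $\rho$.

\emph{Solutions on sectors.} Let $1\le j\le k$. Let $\Omega_j$ be the smallest parallelogram with sides parallel to $1$ and $v_j$ that contains $[\log\rho,\log r]+iI_j$. On it choose a holomorphic frame $E$ with values in $G$ such that $\Phi_R=\Ad(E)\tilde\lambda$ and $\omega=E^{-1}E'$ has zero $\ft$-component. Normalise it to lie in $KU_j$ at $\log r+i\theta_j$. This determines $E$ up to a constant in $T_c$. For $x:\Omega_j\to\g$, the matrix
\begin{equation}\label{eq:gj}
g_j=FEe^xe^{-R\tilde S_j}
\end{equation}
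is constant provided that
\[ x'+R[\tilde S_j',x]=f(x),\qquad f(x)=-\frac{\ad x}{e^{\ad x}-1}\,\omega . \]
By a) and b), each root $\alpha$ determines a vertex $\zeta_\alpha$ of $\Omega_j$ from which every point is reached by a path along which $\re\alpha(\tilde S_j)$ increases at a rate bounded below. Such a path follows a horizontal side and then the direction $\pm v_j$. Fix any vertex $\zeta_0$ and consider the equations
\[ x_\alpha(\zeta)=\int_{\zeta_\alpha}^\zeta e^{R\alpha(\tilde S_j(\tau)-\tilde S_j(\zeta))}f_\alpha(x)\,d\tau,\qquad x_\ft(\zeta)=\int_{\zeta_0}^\zeta f_\ft(x)\,d\tau . \]
For fixed $\rho$, the first integral operator has norm $O(R^{-1})$ on bounded holomorphic functions. Moreover $f_\ft$ vanishes on $\ft$. Use the norm $\sup|x_\ft|+R^{1/2}\sum_\alpha\sup|x_\alpha|$. On a small ball the right-hand sides have Lipschitz constant $O(R^{-1/2})$, and at $x=0$ they have norm $O(R^{-1/2})$. So there is a unique small solution. It depends continuously on the parameter and tends to $0$.

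Now let $\rho$ tend to $0$ with $R$, so slowly that $x\to0$ still holds and $E$ is subexponential. Since $\|F\|\le e^{CR|z|}$, evaluating \eqref{eq:gj} at $|z|=\rho$ shows that $g_j$ is subexponential. Extend all data to $j\in\Z$ by the monodromy, so that $g_{j+k}=g_j\dot w$.

\emph{Correction.} At $\log r+i\theta_j$, the matrix $e^{-R\tilde S_j}g_j^{-1}g_{j+1}e^{R\tilde S_{j+1}}$ is bounded by \eqref{eq:gj}. Lemma \ref{lemm:contract} therefore applies to $g_j^{-1}g_{j+1}$. So $(g_1,\dots,g_k)$ satisfies the polynomial equations of $\hat Y$ up to an exponentially small error.

The distance from a point to a real algebraic set is bounded by a positive power of this error times a polynomial in the norm of the point \cite{Hor58}. Hence our point is at distance $O(e^{-c'R})$ from $\hat Y$, for some $c'>0$. As $\hat Y$ is a closed algebraic submanifold, the nearest point projection is defined and continuous on a tube whose width decays at most polynomially. It commutes with $T_c^k$. Applying it gives a continuous map $g:C\to Y$.

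After decreasing $c'$, the projection multiplies $g_j$ on the right by $1+O(e^{-c'R})$. Choose $r_1<r$ with $\|\tilde S_j\|\le c'/4$ on $|z|=r_1$. There we obtain
\[ F^{-1}g_je^{RS}=E\,(1+o(1))\,e^{R(S-\tilde S_j)}, \]
and $E$ is bounded. Finally, $S-\tilde S_j\to0$ if $\chi(\Phi_R)\to b$, and $S=\tilde S_j$ if $\chi(\Phi_R)=b$.
\end{proof}

\subsection{The local homotopy type}
The clutching construction identifies $\bN(\partial D)$ with $(\dot wT)_{hT}$, where $T$ acts by conjugation.

\begin{theo}\label{theo:local}
There is a weak equivalence $\bM(D)\simeq V_{hT}$. Under it, the restriction $\bM(D)\to\bN(\partial D)$ is induced by the product map $V\to\dot wT$.
\end{theo}

\begin{proof}
\emph{The map.} The function $\sum_{j=1}^k\operatorname{tr}g_j^*g_j$ is proper on $\hat Y$ and has finitely many critical values. Its gradient flow retracts $Y$ onto a compact sublevel set $Y_0$. This retraction is $K$-equivariant and preserves subexponential bounds. The invariant algebraic set $J$ is a $K$-equivariant retract of a neighbourhood in $\g[z]/z^\nu$ \cite{Ja76}. Let $\pi$ be such a retraction.

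For $g\in Y_0$, the jets of $\Phi_{R,1}(g)$ are bounded and approach $J$ by Proposition \ref{prop:RH}. Add the polynomial that replaces the jet by its image under $\pi$. The right-hand side of \eqref{eq:newton} then tends to $0$ on all of $D$, by the maximum principle. Solving \eqref{eq:newton} with $t=1$ gives, for large $R$, a $K$-equivariant map
\[ \Psi_R:Y_0\to\A_1,\qquad \Psi_R-\Phi_{R,1}\to0\ \text{ uniformly on }D. \]
Let $\Psi:Y\to J$ be the homotopy class of $\jet\Psi_R$, which does not depend on large $R$. Varying $r$ and applying the gradient flow, we see that for subexponential $g:C\to Y$ and any fixed $r$,
\begin{equation}\label{eq:class}
\Psi\circ g\ \simeq\ \pi\jet\Phi_{R,r}(g)\qquad\text{for large }R.
\end{equation}
We show that $\Psi$ is bijective on homotopy classes of maps from any finite complex $C$. Both $Y$ and $J$ have the homotopy type of finite complexes, so $\Psi$ is then a homotopy equivalence. By Lemma \ref{lemm:jet}, $\Psi_R$ is then a weak equivalence.

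\emph{Surjectivity.} By Lemma \ref{lemm:jet}, every class comes from a family $\Phi:C\to\A_1$. Proposition \ref{prop:WKB} gives $F$, $g$ and $r_1$ with $F^{-1}g_je^{RS}$ bounded on the arcs of $\partial D_{r_1}$. Comparing adjacent arcs shows that the $t_j$ are bounded. Since $\Ad(e^{-RS})\log u_j\to0$ near $\theta_j$, the loop $F^{-1}\sigma$ is bounded on $\partial D_{r_1}$.

Let $\tilde F$ be the holomorphic factor of $\sigma$ on this circle. Then $q=F^{-1}\tilde F$ is holomorphic and uniformly bounded on $D_{r_1}$, and
\[ \Phi_{R,r_1}(g)=\Ad(q^{-1})\Phi+R^{-1}q^{-1}\partial_zq . \]
The jet of the last term tends to $0$. The first term is homotopic to $\Phi$ in $\A_{r_1}$: contract $q$ to the positive matrix $q(0)$ by $q(tz)$, and then to $1$. So $\Psi\circ g\simeq\jet\Phi$ by \eqref{eq:class}.

\emph{Injectivity.} Let $g^0,g^1:C\to Y_0$ satisfy $\Psi g^0\simeq\Psi g^1$. The maps $\pi\jet\Phi_{R,1}(g^i)$ are homotopic in $J$. The homotopies can be chosen uniformly bounded, because $J$ retracts onto its intersection with any large ball. Join their ends to $\jet\Phi_{R,1}(g^i)$ by straight segments, and interpolate the terms of order at least $\nu$ linearly. This gives a family over $C\times[0,1]$ joining the two $\Phi_{R,1}(g^i)$, to which Proposition \ref{prop:WKB} applies. We obtain homotopic maps $\tilde g^0,\tilde g^1:C\to Y$. It remains to show that $\tilde g^i\simeq g^i$.

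Drop the index $i$, and let $F$ be the holomorphic factor defining $\Phi_{R,1}(g)$. Replace $\tilde g$ by the homotopic map $F(0)\tilde g$, which is still subexponential. By Propositions \ref{prop:RH} and \ref{prop:WKB}, both $F^{-1}g_je^{RS}$ and $F^{-1}\tilde g_je^{RS}$ are subexponential at $\log r_1+i\theta_j$. So Lemma \ref{lemm:contract} applies to $g_j^{-1}\tilde g_j$. The image of $\tilde g$ in the manifold $\mathcal F$ therefore converges uniformly to that of the fixed map $g$. For large $R$ they are homotopic in $\mathcal F$, and hence in $Y$.

\emph{Boundary values.} We have shown that $\bM(D)\simeq(\A_1)_{hK}\simeq Y_{hK}\simeq V_{hT}$. On $\partial D$, the field $\Psi_R(g)$ is uniformly close to the bounded field
\[ \Ad(h^{-1})\lambda=\Ad\big(F^{-1}g(\theta)\big)\lambda. \]
Join them by short geodesics in $G/T$ for a $K$-invariant metric, and then contract $F$ to $1$ as we did for $q$. This is a $K$-equivariant homotopy to $\Ad(g(\theta))\lambda$ through loops with characteristic polynomial $b$.

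The last loop depends only on the image of $g$ in $G\times^TV$. For $(u_j)\in V$, it is diagonalised by the path from $1$ to $u_1\cdots u_k$ formed by the factors $\exp(\psi\log u_j)$. This path is $T$-equivariant. Hence the associated $N$-bundle has clutching element $u_1\cdots u_k$.
\end{proof}

\section{Langlands correspondence for singular Hitchin fibres}\label{sec:duality}

\subsection{A model over the integers}
Let $b$ be elliptic. Choose disjoint discs $D_{(i)}$ around the $x_i$ as in Section \ref{ssec:varieties}, with monodromies $w_{(i)}$ and Stokes varieties $V_i$. Let $X^\circ$ be the complement of their interiors. Let $\mathbf p$ consist of one base point on each boundary circle, lying in the first sector.

Let $\Rep$ be the variety of homomorphisms from the fundamental groupoid $\Pi_1(X^\circ,\mathbf p)$ to $N$ that lift the monodromy of the cameral cover. The torus $T^m$ acts by changing frames at $\mathbf p$. Using the boundary monodromies and the product maps, define
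\[ Z=\Rep\times_{\prod_i\dot w_{(i)}T}\prod_iV_i . \]

Let $\mathcal T$ be the local system on $X^\circ$ with fibre $T$ associated to the cameral cover. The map $\Rep\to\prod_i\dot w_{(i)}T$ is a map of torsors over the homomorphism of tori
\begin{equation}\label{eq:tori}
H^1(X^\circ,\mathbf p;\mathcal T)\to H^1(\partial X^\circ,\mathbf p;\mathcal T).
\end{equation}
Its cokernel is $H^2(X^\circ,\partial X^\circ;\mathcal T)=\Lambda_{W_b}\otimes\C^*$. This vanishes, since the group of coinvariants $\Lambda_{W_b}$ is finite. Its kernel is the diagonalisable group
\[ P=H^1(X^\circ,\partial X^\circ;\mathcal T). \]
So $Z\to\prod_iV_i$ is a $T^m$-equivariant $P$-torsor. The exponential sequence gives
\[ \pi_0(P)=H^2(X^\circ,\partial X^\circ;\Lambda)=\Lambda_{W_b}. \]

The sheaf $\mathcal T$ acts by automorphisms on the restriction to $X^\circ$ of any Higgs bundle over $b$. An element of $P$ is a flat $\mathcal T$-torsor trivialised along the boundary. Twisting by it over $X^\circ$ defines an action of $P$ on the Hitchin fibre, and on the corresponding stack.

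\begin{prop}\label{prop:global}
For every finite subgroup $\Gamma\subset P$ we have $\bM(X)_{h\Gamma}\simeq(Z/\Gamma)_{hT^m}$.
\end{prop}

\begin{proof}
The surface $X^\circ$ retracts onto a graph with vertex set $\mathbf p$. Hence forgetting the flat structure gives an equivalence $\Rep_{hT^m}\simeq\bN(X^\circ)$, compatible with restriction to the boundary. The map $\Rep\to\prod_i\dot w_{(i)}T$ is a principal bundle, so the pullback defining $Z$ is a homotopy pullback. Lemma \ref{lemm:glue} and Theorem \ref{theo:local} now give $\bM(X)\simeq Z_{hT^m}$.

Twisting does not change the restrictions to the discs and their boundaries, and it commutes with restriction to $X^\circ$. So we may divide $\bM(X)$, $\bN(X^\circ)$ and $\Rep$ by $\Gamma$ in this argument.
\end{proof}

Fix a prime $p$. Since $P$ is diagonalisable, it splits as
\[ P=P^0\times\Gamma\times\Gamma', \]
where $P^0$ is a torus, $\Gamma$ is a finite $p$-group and $\Gamma'$ is finite of order prime to $p$. Thus $\Gamma$ is isomorphic to the $p$-part of $\Lambda_{W_b}$. This is the group in Theorem \ref{intro:3}. Any choice of splitting will do.

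\subsection{Reduction modulo $p$}
The definitions of $\Rep$, $Z$ and $P$ make sense over $\Z$. The homomorphism \eqref{eq:tori} is injective on characters, hence faithfully flat. So $Z\to\prod_iV_i$ remains a $P$-torsor. The splitting of $P$ is a splitting of its character group, and it extends to $\Z$ as well. We use the same letters for these schemes and group schemes.

Let $\mathcal O$ be the ring of Witt vectors of $\F=\bar\F_p$, and choose an embedding $\mathcal O\subset\C$. Over $\mathcal O$, the group scheme $\Gamma'$ is finite \'etale. The special fibre $\Gamma_\F$ is infinitesimal.

\begin{lemm}\label{lemm:good}
Let $\bar Z=(Z/\Gamma)_{\mathcal O}$, let $\ell\neq p$ and let $e\ge0$. For $Q=\mathbb G_m^e\times\bar Z$, the restrictions
\[ H^*_{\textup{\'et}}(Q_\C,\F_\ell)\longleftarrow H^*_{\textup{\'et}}(Q,\F_\ell)\longrightarrow H^*_{\textup{\'et}}(Q_\F,\F_\ell) \]
are isomorphisms. The same holds with any $V_i$ in place of $Z/\Gamma$.
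\end{lemm}

\begin{proof}
Consider a morphism $f$ of smooth $\mathcal O$-schemes which, locally on the target, is the complement of a relative normal crossing divisor in a smooth proper scheme. For every lisse $\F_\ell$-sheaf, the higher direct images under $f$ are lisse and commute with base change \cite[Th.\ finitude, Appendice]{De77}. The tameness required there is automatic, because the generic characteristic is zero \cite[XIII, 2.3]{SGA1}. By the Leray spectral sequence, the conclusion also holds for compositions of such morphisms.

Let $B$ be a Borel subgroup containing $T$. Each arrow in
\[ G^m\times\bar Z\to G^m\times^{T^m}\bar Z\to\prod_iG\times^TV_i\to\prod_i\mathcal F_i\to(G/T)^m\to(G/B)^m\to\operatorname{Spec}\mathcal O \]
is such a composition. The first two are torsors under $T^m$ and $P^0\times\Gamma'$. The third and fifth are bundles of affine spaces. The fourth is covered by Lemma \ref{lemm:brick}, and the last is smooth and projective.

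Since $\mathcal O$ is strictly henselian, the assertion holds for $G^m\times Q$. It therefore holds for the retract $Q$. The proof for $V_i$ is the same, without the second arrow.
\end{proof}

Write $[Z/T^m]_\F$ for the simplicial scheme $(T^m)^\bullet\times Z$ over $\F$. It has an \'etale homotopy type \cite{Fr82}, for which we use the same notation. Recall that a map of spaces or pro-spaces is an equivalence on pro-$\ell$ completions if it is an isomorphism on $\F_\ell$-cohomology \cite{AM69,Mo96}.

\begin{prop}\label{prop:modp}
For $\ell\ne p$ we have
\[ \bM(X)_{h\Gamma}\simeq_\ell[Z/T^m]_\F,\qquad\bM(D_{(i)})\simeq_\ell[V_i/T]_\F. \]
\end{prop}

\begin{proof}
Consider the morphisms of simplicial schemes
\[ [\bar Z/T^m]_\C\longrightarrow[\bar Z/T^m]_{\mathcal O}\longleftarrow[\bar Z/T^m]_\F\longleftarrow[Z/T^m]_\F. \]
In each simplicial degree, the first two are isomorphisms on $\F_\ell$-cohomology by Lemma \ref{lemm:good}. The third is a torsor under an infinitesimal group scheme, hence a universal homeomorphism. So all three are isomorphisms on $\F_\ell$-cohomology.

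By the comparison theorem between \'etale and classical homotopy types \cite[\S8]{Fr82}, the left-hand term has the $\ell$-adic homotopy type of $(Z/\Gamma)_{hT^m}$. Now apply Proposition \ref{prop:global}. The local statement follows in the same way from Theorem \ref{theo:local}.
\end{proof}

\subsection{The duality theorem}
Let $G$ be simple and not simply laced, and let $p\in\{2,3\}$ be the ratio of the squared root lengths. Both the centre and the fundamental group of $G$ are $p$-groups. So a suitable positive multiple of the Killing form gives a $W$-equivariant map
\[ \iota:\Lambda\to\Lambda^L=\operatorname{Hom}(\Lambda,\Z),\qquad\iota(\alpha^\vee)=q_\alpha\alpha, \]
where each $q_\alpha$ is a power of $p$ and the cokernel is a finite $p$-group. This map induces the identification $b\mapsto b^L$ of the Hitchin bases. Its normalisation does not affect the fibres, since Higgs fields can be rescaled.

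By the isogeny theorem \cite[Theorem 9.6.5]{Sp98}, $\iota$ is induced by an isogeny
\[ \varphi:G_\F\to G^L_\F. \]
It maps $T$ onto $T^L$, and the root group of $\alpha$ onto that of $\alpha^\vee$. Since the cokernel of $\iota$ is a $p$-group, $\varphi$ is bijective on geometric points. Being finite, it is a universal homeomorphism.

\begin{theo}\label{theo:duality}
Let $\ell\ne p$ be a prime, and let the discriminant of $b$ be non-zero.
\begin{itemize}
\item[i)] For a small disc $D$ around any zero of the discriminant, $\bM_G(D)\simeq_\ell\bM_{G^L}(D)$.
\item[ii)] If $b$ is elliptic, then $\bM_G(X)_{h\Gamma}\simeq_\ell\bM_{G^L}(X)_{h\Gamma^L}$.
\end{itemize}
Here the spaces for $G^L$ and the group $\Gamma^L$ are those attached to $b^L$.
\end{theo}

\begin{proof}
The map $\iota$ identifies the cameral covers of $b$ and $b^L$. Locally the primitive for $G^L$ is $\iota S$, and $\alpha^\vee(\iota S)=q_\alpha\alpha(S)$ with $q_\alpha>0$. So we can use the same discs and angles for both groups, and then $\varphi(U_j)=U_j^L$.

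The scheme $Z_\F$ is closed in a power of $G_\F$. It is defined by requiring each coordinate to lie in some $U_j$ or in some component of $N$, and by equating certain words in the coordinates. On geometric points $\varphi$ is an isomorphism of groups, which carries these conditions to those defining $Z^L_\F$. Hence it induces a morphism
\[ [Z/T^m]_\F\to[Z^L/(T^L)^m]_\F \]
that is a universal homeomorphism in each simplicial degree. Such a morphism is an isomorphism on \'etale cohomology, so ii) follows from Proposition \ref{prop:modp}.

The same argument applied to $V$ proves i). The local statements in Lemma \ref{lemm:good} and Proposition \ref{prop:modp} do not use ellipticity.
\end{proof}

\begin{exam}
For $G=\mathsf G_2$ or $\mathsf F_4$, the map $b\mapsto b^L$ is a non-trivial automorphism of a single Hitchin base. Suppose that $W_b=W$. Then $\Lambda_{W_b}$ and $T^{W_b}$ are trivial. So the varieties $\Hit_G^{-1}(b)$ and $\Hit_G^{-1}(b^L)$ have the same $\ell$-adic homotopy type for all $\ell\ne p$, whatever the singularities of the cameral curve.
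\end{exam}

\subsection{Symplectic and odd orthogonal fibres}
For both groups $\Lambda=\Z^n$, and $W$ acts by signed permutations. The discriminant is non-zero exactly when $\Sigma$ is reduced. The irreducible components of $\Sigma$ then correspond to the orbits of $W_b$ on $\{\pm e_1,\dots,\pm e_n\}$.

Thus $b$ is elliptic if and only if $\Sigma$ is reduced and $\eta\mapsto-\eta$ preserves each of its components. If there are $c$ components, then $\Lambda_{W_b}$ and $T^{W_b}$ are isomorphic to $(\Z/2)^c$. So are $\Gamma$ and $\Gamma^L$.

\begin{theo}\label{theo:classical}
Let $b$ be elliptic and $\ell$ an odd prime. Then the quotient varieties satisfy
\[ \Hit^{-1}_{\Sp(2n,\C)}(b)/\Gamma\ \simeq_\ell\ \Hit^{-1}_{\SO(2n+1,\C)}(b)/\Gamma^L. \]
If $\Sigma$ is irreducible and $a_{2n}$ has a zero of odd order, then for both values of $\epsilon$
\[ \Hit^{-1}_{\Sp(2n,\C)}(b)\ \simeq_\ell\ \Hit^{-1}_{\SO(2n+1,\C)}(b)^\epsilon. \]
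\end{theo}

\begin{proof}
All stabilisers in the orbifold quotients are $2$-groups. Their maps to the quotient varieties are therefore isomorphisms on $\F_\ell$-cohomology. So the first assertion follows from Theorem \ref{theo:duality}.

Let $\Sigma$ be irreducible. The sum of the coordinates identifies $\Lambda_{W_b}$ with $\Z/2$. Twisting by an element of $P$ changes the topological type of a bundle by the image of its class under $\Lambda_{W_b}\to\pi_1(G)$. For $\SO(2n+1,\C)$ this map is an isomorphism. Hence $\Gamma^L$ exchanges the two halves of the fibre, and the quotient is isomorphic to either half.

Now let $G=\Sp(2n,\C)$, and let $x_i$ be a zero of $a_{2n}$ of odd order. The central element $-1$ is a section of $\mathcal T$ over $\partial D_{(i)}$. Let $\tau\in P$ be its coboundary. Twisting by $\tau$ reglues a Higgs bundle along this circle by $-1$. Since $-1$ extends over the disc, $\tau$ acts trivially on the Hitchin fibre.

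The class of $\tau$ in $\Lambda_{W_b}$ is that of
\[ (1-w_{(i)})\big(\tfrac12,\dots,\tfrac12\big), \]
which is the parity of the number of sign changes in $w_{(i)}$. The product $\lambda_1\cdots\lambda_n$ is a square root of $\pm a_{2n}$, so it changes sign around $x_i$. The parity is therefore odd. Thus $\tau$ lies in the same component of $P$ as the generator of $\Gamma$.

It follows that this generator acts on the fibre by a map homotopic to the identity. Since $\ell$ is odd, the quotient map by $\Gamma$ is an isomorphism on $\F_\ell$-cohomology.
\end{proof}

\begin{rema}
The quotient by $\Gamma$ cannot be omitted when all zeros of $a_{2n}$ have even order. Already for fibres of $\mathfrak{sl}(2)$-type, the symplectic fibre then has twice as many irreducible components as a half of the orthogonal fibre \cite{Ho20}.
\end{rema}

\section{The prime $2$}\label{sec:two}

In this section $M=K_X$. Let $\Gr=G(\C(\!(z)\!))/G(\C[\![z]\!])$ be the affine Grassmannian. It has the homotopy type of the loop space of $G$ \cite{PS86}. For $\gamma\in\g[\![z]\!]$, the affine Springer fibre is
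\[ \Gr_\gamma=\{g\in\Gr\mid\Ad(g^{-1})\gamma\in\g[\![z]\!]\}. \]
We use two known results.
\begin{itemize}
\item[i)] \emph{The product formula} \cite[\S4.15]{Ng10}. Let $b$ be elliptic, and let $\gamma_i$ have characteristic polynomial $b$ near $x_i$. The Hitchin fibre is homeomorphic, as a stack, to $(\prod_i\Gr_{\gamma_i}\times\mathcal P)/\prod_i\mathcal P_i$. Here $\mathcal P$ is the Picard stack of the regular centraliser, and the $\mathcal P_i$ are commutative complex Lie groups.
\item[ii)] \emph{The paving} \cite{GKM06}. Let $h$ be the Coxeter number, and grade the affine roots by height, so that multiplication by $z$ adds $h$. Let $\gamma_0$ be a sum of root vectors for the simple affine roots, and let $\gamma=z^e\gamma_0$. A Schubert cell of $\Gr$ meets $\Gr_\gamma$ in the empty set or in an affine space. The dimension of this space is the number of inversions of the cell of height at most $eh$. The cell lies in $\Gr_\gamma$ if it has no other inversions.
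\end{itemize}
Here the inversions of a cell are the positive affine roots occurring in its tangent space at its torus fixed point.

\begin{theo}\label{theo:two}
Let $n\ge3$ and let $X$ have genus $g\ge4$. There is a section $a_{2n}$ of $K_X^{2n}$ with one zero of order $6n+1$ and all other zeros simple. For $b=(0,\dots,0,a_{2n})$ the spectral curve is irreducible and reduced, and
\[ \pi_3\big(\Hit^{-1}_{\Sp(2n,\C)}(b)\big)=\Z/2,\qquad\pi_3\big(\Hit^{-1}_{\SO(2n+1,\C)}(b)^\epsilon\big)=0. \]
\end{theo}

\begin{proof}
For $x\in X$, the bundle $K_X^{2n}(-(6n+1)x)$ has degree $n(4g-10)-1\ge2g$. So it is base point free, and a general section gives $a_{2n}$. The curve $\eta^{2n}+a_{2n}=0$ is reduced. It is irreducible because the monodromy around a simple zero permutes the sheets cyclically.

For both groups $T^{W_b}=\{\pm1\}\subset T$. In the symplectic case this is the centre. In the orthogonal case, an automorphism $-1\in T$ would split off an $\mathsf O(2n,\C)$-Higgs bundle with determinant $a_{2n}$. This determinant would locally be the square of a Pfaffian, which is impossible. So in both cases the stack is a gerbe over the Hitchin fibre with finite band, and the two have the same $\pi_3$.

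By i), the stack fibres over $\mathcal P/\prod_i\mathcal P_i$ with fibre $\prod_i\Gr_{\gamma_i}$. The base has no homotopy groups in degrees above $2$. We have $h=2n$, and the only non-zero invariant of $\gamma_0$ is a constant multiple of $z$ in degree $2n$. In suitable local trivialisations of $K_X$, we may thus take $\gamma_0$ at the simple zeros and $\gamma=z^3\gamma_0$ at $x$. By ii), $\Gr_{\gamma_0}$ is discrete. Hence $\pi_3$ of the Hitchin fibre is $\pi_3(\Gr_\gamma)$.

Lowering the power of $z$ in an inversion gives another inversion, as long as the root stays positive. So a cell with an inversion of height greater than $3h$ has at least three inversions of height at most $3h$. Let $\Gr^{\le2}$ be the closed union of the cells of complex dimension at most $2$. By ii), it lies in $\Gr_\gamma$, and its complement there is paved by affine spaces of complex dimension at least $3$. The same is true of its complement in $\Gr$. By general position,
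\[ \pi_3(\Gr_\gamma)=\pi_3(\Gr^{\le2})=\pi_3(\Gr)=\pi_4(G) \]
for every component. Finally $\pi_4(\Sp(2n,\C))=\Z/2$, whereas $\pi_4(\SO(2n+1,\C))=0$ for $n\ge3$.
\end{proof}

\begin{rema}
Our equivalences are constructed for one elliptic fibre and one prime $\ell$ at a time. We do not prove that they can be chosen compatibly over the elliptic locus, or that they come from a continuous map between the complex varieties. Non-reduced spectral curves are also left open.
\end{rema}

\end{document}
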